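\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Pp}{\mathcal{P}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Th}{Th}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[Maximal compact subgroups of Hamiltonian groups]{Maximal compact subgroups in the Hamiltonian groups of rational and ruled $4$-manifolds}
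\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a rational or ruled symplectic $4$-manifold other than $\CP^2$. We prove that every compact group of Hamiltonian diffeomorphisms of $M$ lies in a maximal one, and that the maximal ones form finitely many symplectic conjugacy classes. This extends Pinsonnault's finiteness theorem from tori to all compact groups, finite groups included. For rational $M$ we also show that the homologically trivial symplectomorphism group satisfies Quillen's stratification theorem at every prime. Both results come from a finite stratification of spaces of tamed almost complex structures, and neither requires knowing the topology of the strata.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\om)$ be a closed symplectic manifold, and let $\Ham(M,\om)\subset\Symp(M,\om)$ be its groups of Hamiltonian and of symplectic diffeomorphisms, with the $C^\infty$-topology. One expects $\Ham(M,\om)$ to retain some features of a compact Lie group, and its compact subgroups are the natural place to test this. Pinsonnault~\cite{Pi} proved that in dimension four the maximal tori of $\Ham(M,\om)$ form finitely many classes under conjugation by $\Symp(M,\om)$. The corresponding statement for diffeomorphism groups already fails on $S^2\times S^2$.

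The proof in~\cite{Pi} rests on the classifications of Delzant and Karshon, and so on moment maps. Finite groups have no moment map, and they need not lie in connected groups. Chiang and Kessler showed that homologically trivial cyclic actions on $S^2$-bundles over $S^2$ extend to circle actions~\cite{CK1}, but that this fails on a six-point blow-up of $\CP^2$~\cite{CK2}. Lindsay and Zhang~\cite{LiZ} found similar examples on irrational ruled manifolds. Much is known about which abstract finite groups act, see~\cite{Ch,CLW,Mu}. Our first result concerns the actions themselves. As usual, rational and ruled manifolds are allowed to be non-minimal. We write $\Symp_h(M,\om)$ for the group of symplectomorphisms acting trivially on $H_2(M;\Z)$.

\begin{thm}\label{Finiteness}
Let $(M,\om)$ be a rational or ruled symplectic $4$-manifold other than $\CP^2$. Every compact subgroup of $\Ham(M,\om)$ is contained in a maximal compact subgroup, and the maximal compact subgroups form finitely many classes under conjugation by $\Symp_h(M,\om)$. If $M$ is rational, the same holds for the compact subgroups of $\Symp_h(M,\om)$.
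\end{thm}

There is no restriction on the number or on the sizes of the blow-ups. The theorem transfers the finiteness properties of compact Lie groups to $\Ham(M,\om)$. For instance,

\begin{cor}\label{FiniteGroups}
Let $(M,\om)$ be as in Theorem~\ref{Finiteness}.
\begin{enumerate}
\item Up to symplectic conjugation, a finite group has only finitely many homomorphisms to $\Ham(M,\om)$.
\item There is a constant $N(M,\om)$ such that every finite subgroup of $\Ham(M,\om)$ has a subgroup of index at most $N(M,\om)$ that lies in a torus of $\Ham(M,\om)$.
\end{enumerate}
\end{cor}

Following McDuff~\cite{M4}, we work with the space $\A_a$ of almost complex structures tamed by some symplectic form in the class $a$. We show that $\A_a\cap\A_b$ is obtained from $\A_b$ by removing finitely many strata of even codimension. This has the following consequence.

\begin{lemma}\label{Injectivity}
Suppose $\A_a\subset\A_b$. For every smooth action of a compact Lie group $K$ on $M$ that is trivial on $H_2(M;\Z)$, the inclusion $\A_a^K\subset\A_b^K$ of the spaces of invariant structures is injective on path components.
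\end{lemma}

Together with Pinsonnault's lemma on exceptional classes of minimal area, this allows us to shrink the smallest blow-up and argue by induction. When the blow-up is enlarged again some actions are lost, and the normal representations of the strata control which of their subgroups remain.

The same strata give information on cohomology. The homotopy type of $\Symp_h(M,\om)$ has been computed for various rational manifolds with small $b_2$, see~\cite{Gr,AM,AGK,LP,ALLP}. In general it is far from that of a compact group: its rational cohomology can be infinitely generated~\cite{Pi}. Modulo nilpotent elements, however, the mod $p$ cohomology of its classifying space obeys the theorems of Quillen~\cite{Qu} and Lannes for compact Lie groups. Let $\Rep(K,G)$ denote the set of conjugacy classes of continuous homomorphisms $K\to G$.

\begin{thm}\label{Quillen}
Let $(M,\om)$ be a rational symplectic $4$-manifold other than $\CP^2$, let $G=\Symp_h(M,\om)$, and let $p$ be a prime.
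\begin{enumerate}
\item For every elementary abelian $p$-group $V$, the assignment $\rho\mapsto B\rho^*$ is a bijection from $\Rep(V,G)$ to the set of algebra maps $H^*(BG;\F_p)\to H^*(BV;\F_p)$ that commute with the Steenrod operations.
\item Let $E$ range over the elementary abelian $p$-subgroups of $G$, with morphisms induced by conjugation. The restriction map
\[q\colon H^*(BG;\F_p)\to\varprojlim H^*(BE;\F_p)\]
is an $F$-isomorphism: its kernel consists of nilpotent elements, and every element of the limit has some $p^k$-th power in its image.
\end{enumerate}
\end{thm}

It follows that torus actions are detected by homotopy theory. For an $M$-bundle $\pi$ over $BT^r$, let $e$ and $p_1$ be the Euler and Pontryagin classes of the vertical tangent bundle. The fibre integral $\pi_!(e\,p_1)\in H^4(BT^r;\Z)$ is a quadratic form on the Lie algebra of $T^r$.

\begin{cor}\label{Tori}
Let $(M,\om)$ be as in Theorem~\ref{Quillen}. Then $(M,\om)$ admits an effective Hamiltonian $T^r$-action if and only if there is an $M$-bundle over $BT^r$, with structure group $\Symp(M,\om)$, for which $\pi_!(e\,p_1)$ is nondegenerate.
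\end{cor}

Several questions are not settled here. Our induction stops at $S^2$-bundles, so it does not treat finite groups acting on $\CP^2$ (see~\cite{Ch}), nor groups acting nontrivially on $H_2$. We also do not consider $4$-manifolds that are neither rational nor ruled. These have no Hamiltonian circle actions, and conjecturally no Hamiltonian diffeomorphisms of finite order other than the identity~\cite{AS}.

\section{Negative curves in symplectic $4$-manifolds}

In this section we construct the stratification. We first recall the facts we need about rational and ruled manifolds, and then describe the taming classes of an almost complex structure in terms of its curves.

\subsection{Notation and known results}\label{Known}

Throughout, $M$ is a symplectic $S^2$-bundle over a closed surface $\Sigma$, or a blow-up of one. We identify $H^2$ with $H_2$. Let $c_1=c_1(M,\om)$, and let $\Pp$ be the component of $\{a\in H^2(M;\R):a\cdot a>0\}$ containing $[\om]$. It is convex because $b_2^+=1$. For $a\in\Pp$, let $\A_a$ be the space of almost complex structures with first Chern class $c_1$ that are tamed by a symplectic form in the class $a$. This is a $C^0$-open condition. Let $D$ be the group of diffeomorphisms acting trivially on $H_2$, and let $G=\Symp_h(M,\om)$. The Borel construction of a $D$-space $X$ is written $X_D$. A \emph{curve} is a closed, reduced and irreducible $J$-holomorphic curve.

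We use the following results.
\begin{itemize}
\item[(F1)] Two symplectic forms with the same cohomology class and the same $c_1$ differ by an element of $D$. The set of exceptional classes depends only on $c_1$. Distinct exceptional classes intersect nonnegatively, and homologous exceptional spheres are isotopic~\cite{M2,M3,LM,LL2}.
\item[(F2)] If $J\in\A_b$ for some $b\in\Pp$, every integral class in $\Pp$ has a positive multiple that is a sum of classes of curves. This follows from Taubes' theorem and the wall-crossing formula~\cite{Ta,LL1}.
\item[(F3)] If $b_2\geq3$ and $J\in\A_a$, every exceptional class of minimal $a$-area is represented by an embedded $J$-holomorphic sphere~\cite[Lemma~1.2]{Pi}.
\item[(F4)] Let $b_2=2$, and let $F$ be the fibre class, chosen of smallest $a$-area if $M=S^2\times S^2$. For $J\in\A_a$, the $J$-holomorphic spheres in class $F$ are the fibres of a smooth fibration $M\to\Sigma$~\cite{Gr,M2,AM}.
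\end{itemize}

If $a=[\om]$, then (F1) and Moser's theorem identify the space of symplectic forms with classes $a$ and $c_1$ with $D/G$. The space of pairs $(\om',J)$, where $\om'$ is such a form and tames $J$, projects with contractible fibres to $D/G$ and to $\A_a$. Hence, as in~\cite{M4},
\begin{equation}\label{BG}
(\A_{[\om]})_D\simeq BG.
\end{equation}

\subsection{Taming classes}

A \emph{positive current} on $(M,J)$ is a functional $T(\alpha)=\int\alpha(L)\,d\mu(L)$ on $2$-forms, where $\mu$ is a finite positive measure on the bundle of complex tangent lines, viewed as unit bivectors for a Hermitian metric. We write $\|T\|$ for the projection of $\mu$ to $M$. By Sullivan's duality~\cite{Su}, a class $a$ contains a form taming $J$ if and only if $a\cdot[T]>0$ for every nonzero closed positive current $T$.

The next statement is of the Nakai--Moishezon type studied by Li and Zhang~\cite{LZ}. We need it for arbitrary $J$, so we include a proof. Related arguments with currents appear in~\cite{El,Ca}, and the identity~\eqref{Angle} is also used in~\cite{OA}.

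\begin{prop}\label{NM}
Let $a,b\in\Pp$ and $J\in\A_b$. Then $J\in\A_a$ if and only if $a\cdot C>0$ for every curve $C$.
\end{prop}

\begin{proof}
The condition is clearly necessary. For the converse, let $T\neq0$ be a closed positive current and let $C$ be a curve. Below, $c$ denotes positive constants independent of $\eps$.

Choose vector fields $X_1,\dots,X_m$ spanning $TM$, and let $\phi_v$ be the time-one flow of $\sum v_iX_i$. Average the currents $(\phi_{\eps v})_*[C]$ against a smooth probability density supported in the unit ball of $\R^m$ and positive at $0$. The result is a smooth closed $2$-form $C_\eps$ dual to $C$, supported in the $c\eps$-neighbourhood $N_\eps$ of $C$. At a point $x$ we have
\[C_\eps(L)=\int L\wedge P\;d\lambda_x(P),\]
where $\lambda_x$ is a positive measure on unit oriented planes that are $O(\eps)$-close to complex lines. The area of $C$ in a ball of radius $r$ centred on $C$ is comparable to $r^2$. So $\lambda_x$ has mass at most $c\eps^{-2}$, and at least $\eps^{-2}/c$ if $x$ is within $\eps/c$ of $C$. Splitting into self-dual and anti-self-dual parts gives
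\begin{equation}\label{Angle}
L\wedge P=\tfrac12|L-P|^2-|L^+-P^+|^2.
\end{equation}
All complex lines at $x$ have the same self-dual part, so the last term is $O(\eps^2)$. Therefore
\begin{equation}\label{Estimate}
[T]\cdot C=T(C_\eps)\geq\tfrac12\iint|L-P|^2\,d\lambda\,d\mu-c\,\|T\|(N_\eps).
\end{equation}
Letting $\eps\to0$, we see that $[T]\cdot C\geq0$ whenever $\|T\|(C)=0$.

We claim that in general the restriction $1_CT$ is a constant multiple of $[C]$. Near a regular point choose coordinates $(z,w)$ with $C=\{w=0\}$. The planes $P$ are $O(\eps)$-close to $\ker dw$, so~\eqref{Estimate} gives
\[\int_{|w|\leq\eps}\big|\,dw|_L\big|^2\,d\mu=O(\eps^2).\]
In particular $1_CT$ is tangent to $C$. Let $\chi_\eps=\chi(|w|/\eps)$ be a cutoff supported in $|w|\le\eps$ and equal to $1$ near $C$. For a $1$-form $\alpha$ supported in the chart, closedness of $T$ and the Cauchy--Schwarz inequality give
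\[|T(\chi_\eps d\alpha)|=|T(d\chi_\eps\wedge\alpha)|\leq c\,\|T\|(\{0<|w|\leq\eps\})^{1/2}\longrightarrow0.\]
So $1_CT$ is closed along the connected regular part of $C$, where it must be a constant multiple of $[C]$. The singular points carry no mass. To see this, apply $T$ to $d(\chi_\eps\beta)$, where $\chi_\eps$ now cuts off an $\eps$-ball about a point and $\beta$ is a local primitive of a taming form vanishing at that point. This proves the claim.

Distinct curves meet in finite sets, so at most countably many curves carry mass. Thus $T=\sum\theta_i[C_i]+R$, where $\theta_i>0$ and $R$ is a closed positive current with no mass on any curve. By~\eqref{Estimate} and (F2), $[R]$ is nonnegative on $\Pp$, so $[R]\in\overline\Pp$. If $R\ne0$ then $b\cdot[R]>0$, hence $[R]\neq0$ and $a\cdot[R]>0$ by the light cone lemma. It follows that $a\cdot[T]>0$.
\end{proof}

\subsection{Strata}

Curves with cusps can have infinitesimal deformations, so the set of structures carrying such a curve need not be a submanifold. We deal with this by recording the positions of the cusps.

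\begin{defn}\label{Stratum}
Let $X$ be a $D$-invariant open subset of $\A_b$ or of $\A_b\times M$. A \emph{stratum} in $X$ is a closed invariant subset $Z$ together with an equivariant continuous map $s\colon Z\to N$, where $N$ is the manifold of $l$-element subsets of $M$ for some $l\geq0$. We require the graph of $s$ to be a submanifold of $X\times N$ of finite codimension, with stably complex normal bundle $\nu$. We put $\tau=s^*TN$, which is a complex vector bundle.
\end{defn}

Here \emph{stably complex} means that $\nu$ is a virtual difference of complex bundles over compact subsets of $Z_D$, and that $\nu_x$ is a virtual difference of complex representations of any compact group $K$ fixing $x$. In particular the integer
\[n_K(x)=\dim\nu_x^K-\dim\tau_x^K\]
is even.

\begin{prop}\label{Chain}
For $a,b\in\Pp$ there is a finite chain of invariant open sets
\[\A_b=X_0\supset X_1\supset\dots\supset X_m=\A_a\cap\A_b\]
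in which each $X_{i-1}\setminus X_i$ is a stratum in $X_{i-1}$.
\end{prop}

\begin{proof}
Call a class $A$ \emph{bad} if $a\cdot A\leq0$ and $A$ is the class of a curve for some $J\in\A_b$. By Proposition~\ref{NM}, we have to remove the structures that carry a curve in a bad class. A bad class is orthogonal to a point of the compact segment $[a,b]\subset\Pp$. Hence $A\cdot A\leq-\eta|A|^2$ for a fixed norm and a fixed $\eta>0$. The adjunction inequality gives $A\cdot A\geq c_1\cdot A-2$. So there are finitely many bad classes, and each is represented by at most one curve for a given $J$.

Order them as $A_1,A_2,\dots$ by nondecreasing $b$-area. A Gromov limit of curves in class $A_j$ is either a curve in that class, or has a bad component of smaller area. So once the structures carrying $A_1,\dots,A_{j-1}$ have been removed, those carrying $A=A_j$ form a closed subset of what remains.

We subdivide this subset. Let $u\colon S\to M$ be the normalization of the curve. Its \emph{type} consists of the genus $g$ of $S$, the orders $r_1,\dots,r_k$ of the zeros $z_1,\dots,z_k$ of $du$, and the partition of these zeros according to their images. Let $l$ be the number of parts. By adjunction, there are finitely many types. In a Gromov limit the genus cannot increase, and if it is unchanged the maps converge smoothly. In that case zeros of $du$ can only be created, increase in order, or merge, and their images can only come together. Thus a limit either has the same type, or has lexicographically smaller $(g,-\sum r_i,k,l)$. We remove the types in this order, so that each of them, say $Z$, is closed when its turn comes. Let $s\colon Z\to N$ record the set $\{u(z_i)\}$.

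By transversality for jets of simple curves~\cite{Oh,Ze}, the universal moduli space $\mathcal M$ of curves of the given type is a manifold, and its projection to $\A_b$ is Fredholm. (One works in Banach completions and returns to smooth structures by elliptic regularity, as in the appendices of~\cite{AGK}.) The linearized problem is a real Cauchy--Riemann operator with finitely many complex parameters and complex constraints. Deforming the operator to its complex linear part shows that its index is stably complex. By the previous paragraph, $\mathcal M\to\A_b\times N$ is a homeomorphism onto the graph of $s$. If it is an immersion, then $\nu$ is $\tau$ minus this index, and we are done.

A tangent vector in the kernel gives a section $\xi$ of $u^*TM$ that solves the linearized equation with $J$ fixed and satisfies $\xi(z_i)=0$. The image of $du$ extends to a complex line subbundle of $u^*TM$, and $\xi$ projects to a solution of a Cauchy--Riemann equation on the quotient line bundle~\cite{IS}. The degree of the quotient is
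\[c_1\cdot A-2+2g-\textstyle\sum r_i\leq A\cdot A<0,\]
so this projection vanishes. Thus $\xi=du(v)$ for a vector field $v$ defined away from the $z_i$. The linearized constraint at $z_i$ says that $d\xi=O(|z-z_i|^{r_i-1})$. Since $\xi(z_i)=0$, the field $v$ is bounded. As $\bar\partial v$ is given by the smooth variation of the complex structure of $S$, the field $v$ extends smoothly. So the tangent vector is an infinitesimal reparametrization, and is zero in $T\mathcal M$.
\end{proof}

\section{Conjugacy classes of maximal compact subgroups}

In this section we prove Theorem~\ref{Finiteness}. We first describe what happens to group actions when a stratum is removed. We then treat $S^2$-bundles and small blow-ups. By the Bochner--Montgomery theorem, compact subgroups of $D$ are Lie groups acting smoothly.

\subsection{Actions and strata}

Let $X$ be a $D$-space and $K$ a compact Lie group. A \emph{$K$-pair} in $X$ is a pair $(\rho,x)$, where $\rho\colon K\to D$ is a smooth action, not necessarily effective, and $x\in X^\rho$. Two pairs are \emph{equivalent} if they are related by the action of $D$ and by paths in $X^\rho$. Let $\Psi_K(X)$ be the set of equivalence classes. Pairs can be pulled back along homomorphisms $H\to K$.

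\begin{lemma}\label{Moser}
There is a natural bijection $\Rep(K,G)\cong\Psi_K(\A_{[\om]})$.
\end{lemma}

\begin{proof}
A symplectic action of $K$ preserves a nonempty connected space of $\om$-tame structures. Conversely, given $(\rho,J)$, averaging gives an invariant taming form in the class $[\om]$, and (F1) carries it to $\om$. The invariant taming forms in this class form a convex set, so a path of invariant structures is tamed by a path of them. The equivariant Moser theorem shows that the resulting element of $\Rep(K,G)$ is well defined.
\end{proof}

\begin{lemma}\label{Removal}
Let $Z$ be a stratum in $X$, and let $U=X\setminus Z$. Then
\[\Psi_K(X)=\Psi_K(U)\sqcup\Psi_K(Z)_0,\]
where $\Psi_K(Z)_0$ consists of the classes with $n_K=0$.
\end{lemma}

\begin{proof}
Fix $\rho$. The fixed set of the graph of $s$ is a submanifold of $X^\rho\times N^\rho$ with normal bundle $\nu^K$. Its projection to $X^\rho$ is an injective Fredholm map of index $-n_K$ with image $Z^\rho$. Locally it has the form $(y,z)\mapsto(y,h(y,z))$, with $z\in\R^d$ and $h(y,z)\in\R^{d+n_K}$. By invariance of domain, $n_K\geq0$, and the map is open where $n_K=0$. So the part of $Z^\rho$ with $n_K=0$ is open and closed in $X^\rho$. On the rest of $Z^\rho$ we have $n_K\geq2$, and by Sard's theorem generic points and paths avoid it. Hence every other component of $X^\rho$ meets $U^\rho$ in a nonempty connected set.
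\end{proof}

The last sentence of this proof and Proposition~\ref{Chain} give Lemma~\ref{Injectivity}. The next lemma is the source of finiteness.

\begin{lemma}\label{Noether}
Suppose $\A_a\subset\A_b$, and let $\alpha\in\Psi_K(\A_b)$. There are finitely many closed subgroups $K_i\subset K$ with $\alpha|_{K_i}\in\Psi_{K_i}(\A_a)$ such that every homomorphism $h\colon H\to K$ with $h^*\alpha\in\Psi_H(\A_a)$ is conjugate in $K$ to one with image in some $K_i$.
\end{lemma}

\begin{proof}
By Proposition~\ref{Chain}, it is enough to treat the removal of one stratum, $U=X\setminus Z$. We use induction on the dimension of $K$, and then on its number of components. If $\alpha\in\Psi_K(U)$, take $K$ itself. Otherwise $\alpha=(\rho,x)$ with $x\in Z$ and $n_K(x)=0$. If $h^*\alpha\in\Psi_H(U)$, then $n_{h(H)}(x)\neq0$ by Lemma~\ref{Removal}. So $h(H)$ fixes a vector of $\nu_x\oplus\tau_x$ that is not fixed by $K$. A finite dimensional representation has finitely many conjugacy classes of isotropy groups. Hence $h(H)$ is conjugate into one of finitely many proper closed subgroups of $K$, to which the induction hypothesis applies.
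\end{proof}

Call an action \emph{admissible} if it is trivial on $H_1(M;\Z)$ and each group element has a fixed point. Actions by Hamiltonian diffeomorphisms are admissible, by the Arnold conjecture in dimension four~\cite{HS}. If $M$ is rational, all actions through $D$ are admissible, by the Lefschetz theorem. We say that $X$ has \emph{finite type} if there are finitely many admissible pairs in $X$ such that every admissible pair is equivalent to a pull-back of one of them. By Lemmas~\ref{Removal} and~\ref{Noether}, finite type passes from $\A_b$ to any $\A_a\subset\A_b$.

\begin{lemma}\label{Product}
If $\A_a$ has finite type, then so does $\A_a\times M$.
\end{lemma}

\begin{proof}
Up to equivalence, an admissible pair in $\A_a\times M$ has the form $(\rho_i\circ h,J_i,x)$, where $(\rho_i,J_i)$ is a $K_i$-pair from the finite list for $\A_a$. It is pulled back from the stabilizer of $x$ in $K_i$. The compact $K_i$-manifold $M$ has finitely many orbit types, and the fixed set of each stabilizer has finitely many components. So finitely many pairs suffice.
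\end{proof}

\subsection{Sphere bundles}

Let $b_2(M)=2$, and let $a$ be a class with $\A_a\ne\emptyset$. If $(\rho,J)$ is a $K$-pair in $\A_a$, the fibration $\pi\colon M\to\Sigma$ of (F4) is $K$-equivariant. Call an almost complex structure \emph{fibred} if it makes the fibres of $\pi$ holomorphic and induces the given orientations. At a point, such a structure consists of complex structures on the vertical plane and on the quotient plane, and an element of an affine space. So the invariant fibred structures form a contractible space. The same holds if we also require a given invariant section to be holomorphic. By Thurston's construction, any compact family of fibred structures lies in $\A_{a+tF}$ for large $t$.

Suppose first that $\Sigma=S^2$. Let $Z_k\subset\A_a$, for $k\geq1$, consist of the structures with a holomorphic section of square $-k$. On $S^2\times S^2$, let $Z_0$ consist of those with two transverse holomorphic rulings. The finitely many nonempty $Z_k$ partition $\A_a$. When they are removed in order of decreasing $k$, each is a stratum with $l=0$. Let $J_k\in Z_k$ be a Hirzebruch complex structure, and let $K_k$ be a maximal compact subgroup of the identity component of its automorphism group. Then
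\begin{equation}\label{Hirzebruch}
BK_k\to(Z_k)_D\quad\text{is a weak equivalence.}
\end{equation}
For these facts see~\cite{Gr,AM,M4}.

\begin{lemma}\label{RationalBase}
The map $\Rep(K,K_k)\to\Psi_K(Z_k)$, $h\mapsto(h,J_k)$, is onto. In particular $\A_a$ has finite type.
\end{lemma}

\begin{proof}
Let $(\rho,J)$ be a pair in $Z_k$ with $k\ge1$. The negative section $C$ is invariant. Uniformizing the fibres makes $M\setminus C$ an equivariant bundle of complex affine lines, which has an invariant section by averaging. So $M=\mathbb P(L\oplus\C)$ for an equivariant complex line bundle $L$. An invariant complex structure on $S^2$ and an invariant connection on $L$ now give an invariant Hirzebruch structure on $M$. After conjugation in $D$ it equals $J_k$, and $\rho(K)\subset K_k$.

Join $J$ to $J_k$ through invariant fibred structures for which $C$ is holomorphic. For these, the class of every curve is a nonnegative combination of $F$ and $C$. By Proposition~\ref{NM} the path stays in $\A_a$, and so in $Z_k$.

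If $k=0$, the two rulings identify $M$ equivariantly with a product of spheres. We argue in the same way, keeping both rulings holomorphic.
\end{proof}

\begin{lemma}\label{IrrationalBase}
If $\Sigma$ has positive genus, then $\A_a$ has finite type.
\end{lemma}

\begin{proof}
Let $(\rho,J)$ be admissible. The induced action on $\Sigma$ preserves a conformal structure, is trivial on $H_1$, and each of its elements has a fixed point. Hence it is trivial. After choosing invariant round metrics on the fibres, $K$ acts through a closed subgroup $\bar K\subset\SO(3)$, and the structure group reduces to the centralizer of $\bar K$. We claim that one of the following holds.
\begin{enumerate}
\item The action is pulled back from the circle action on $\mathbb P(L\oplus\C)$, and $|\deg L|$ is bounded in terms of $a$.
\item The structure group reduces to a subgroup $B$ of a Klein four-group, and the action is pulled back from that of the centralizer of $B$.
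\end{enumerate}
If $\bar K$ is trivial, (1) holds with $\deg L\in\{0,1\}$. If $\bar K$ is nontrivial and both $\bar K$ and the structure group lie in $\SO(2)$, the two fixed sections are $J$-holomorphic. They have squares $\pm\deg L$ and positive area, which gives (1). If $\bar K$ is not conjugate into $\SO(2)$, its centralizer lies in a Klein four-group and (2) holds. There remains $\bar K=\Z/2$, with a non-orientable $\mathrm O(2)$-bundle. Such a bundle over $\Sigma$ is determined by $w_1\neq0$ and $w_2$, so it is a sum of two real line bundles, and again (2) holds.

Cases (1) and (2) give finitely many admissible model actions. Choose an invariant fibred structure for each, and $t_0\geq0$ such that these all lie in $\A_{a+t_0F}$. The spaces $\A_{a+tF}$ increase with $t\geq0$, since $F$ meets every curve nonnegatively. Our pair is equivalent to a pull-back of a model in $\A_{a+tF}$ for some large $t$. By Lemma~\ref{Injectivity} this already holds in $\A_{a+t_0F}$. Now apply Lemma~\ref{Noether} to each model.
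\end{proof}

\subsection{Small blow-ups}

Suppose that $b_2(M)\geq3$ and $a=[\om]$. Let $E$ be an exceptional class of minimal area $\delta$. Blowing it down gives a manifold $M'$ of the same kind, with class $a'$ and group $D'$. Put $a_s=a'-sE$ for $0\leq s\leq\delta$, so that $a=a_\delta$.

\begin{lemma}\label{Small}
There is $\eps\in(0,\delta]$ such that $Y=\A_{a_\eps}$ contains $\A_{a_s}$ for all $s\in(0,\delta]$. Every $J\in Y$ has an embedded holomorphic sphere in class $E$.
\end{lemma}

\begin{proof}
By (F1), $E$ is of minimal area for each $a_s$, so (F3) gives the sphere for every $J\in\A_{a_s}$. All other curves meet it nonnegatively. By Proposition~\ref{NM}, $\A_{a_s}$ therefore grows as $s$ decreases. As in the proof of Proposition~\ref{Chain}, only finitely many integral classes satisfy the adjunction inequality and are orthogonal to some $a_s$ with $s\in[0,\delta]$. So $\A_{a_s}$ is independent of $s$ for small $s>0$.
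\end{proof}

The next lemma is an equivariant form of the usual comparison between exceptional spheres and points, see~\cite{LP}.

\begin{lemma}\label{Blowup}
Let $Y'=\A_{a'}(M')\times M'$. There is a weak equivalence $Y_D\simeq Y'_{D'}$ under which the universal $M$-bundle is the blow-up of the universal $M'$-bundle along its tautological section. There are bijections $\Psi_K(Y)\cong\Psi_K(Y')$, compatible with pull-backs, with admissibility, and with the induced maps from $BK$ to the Borel constructions.
\end{lemma}

\begin{proof}
Realize $M$ as the complex blow-up $\beta\colon M\to M'$ in a chart centred at a point $x_0$. Let $P\subset\A_{a'}(M')$ consist of the structures that are standard near $x_0$. Let $Q\subset D'$ consist of the diffeomorphisms that are unitary near $x_0$. In compact families, we require these conditions to hold on a common neighbourhood. Blowing up identifies $Q$ with the group of elements of $D$ that are unitary near the exceptional divisor.

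It also identifies $P$ with the set of structures in $Y$ that are standard near the divisor. Indeed, suppose $\om'$ tames $J'\in P$. Let $\sigma$ be a closed $(1,1)$-form in the class $-E$, supported near the divisor and positive on it. Then $\beta^*\om'+s\sigma$ tames the blow-up of $J'$ for small $s>0$, and Lemma~\ref{Small} applies. Conversely, suppose the blow-up of $J'$ lies in $Y$. A nonzero closed positive current $T$ on $M'$ has a plurisubharmonic potential near $x_0$, so it pulls back to a closed positive current in the class $\beta^*[T]$. Hence $a'\cdot[T]=a_\eps\cdot\beta^*[T]>0$, and $J'\in\A_{a'}(M')$ by Sullivan's duality.

We thus have maps from the $Q$-space $P$ to $Y$ and to $Y'$. We show that the first induces a weak equivalence of Borel constructions and bijections on $\Psi_K$. Each $J\in Y$ has a unique sphere $S_J$ in class $E$, and it depends continuously on $J$. A \emph{collar} for $J$ is a germ of diffeomorphism from a neighbourhood of the zero section of $\mathcal O(-1)$ to a neighbourhood of $S_J$, whose differential is complex linear along the zero section. We take collars modulo $\U(2)$. There are three steps.

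First, a collar amounts to a round metric of fixed area in the conformal class of $S_J$, a Hermitian metric and a unitary connection of constant curvature on its normal bundle, and a tubular neighbourhood germ with complex linear differential. These choices form a contractible space, and so do the choices invariant under a compact group preserving $J$. We may therefore replace $Y$ by the space of structures with a collar.

Second, $D$ acts transitively on the collars that occur, by (F1) and the uniqueness of tubular neighbourhoods. The stabilizer of the standard collar is $Q$. By isotopy extension, we may fix the standard collar and replace $D$ by $Q$.

Third, a structure with the standard collar agrees with the standard complex structure at the points of the divisor. Interpolating in a thin $\U(2)$-invariant neighbourhood deforms it into $P$. The deformation is $C^0$-small, so it stays in $Y$. It can be performed on compact families, fixes structures that are already standard, and commutes with any given compact subgroup of $Q$.

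The same three steps apply to $Y'$, with charts at the marked point in place of collars. Admissibility is preserved because $H_1(M)=H_1(M')$ and every element of $Q$ has a fixed point on both manifolds.
\end{proof}

\subsection{Proof of Theorem~\ref{Finiteness}}

We show by induction on $b_2$ that $\A_{[\om]}$ has finite type. For $b_2=2$ this is Lemmas~\ref{RationalBase} and~\ref{IrrationalBase}. If it holds for $M'$, then $Y'$ has finite type by Lemma~\ref{Product}, and so does $Y$ by Lemma~\ref{Blowup}. Since $\A_{[\om]}\subset Y$, Lemma~\ref{Noether} completes the induction.

By Lemma~\ref{Moser}, there are admissible compact subgroups $G_1,\dots,G_m$ of $G$ such that every admissible compact subgroup is conjugate in $G$ into one of them. Each circle in $G_i$ has a fixed point, so it is Hamiltonian~\cite{M1}. Thus $G_i\cap\Ham(M,\om)$ is open in $G_i$, and hence compact. Since $\Ham(M,\om)$ is normal in $G$, each of its compact subgroups is conjugate into some $G_i\cap\Ham(M,\om)$.

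In either list, discard one at a time the groups that are conjugate into another remaining one. A compact Lie group is not isomorphic to a proper closed subgroup of itself, so the groups that are left are maximal. \qed

\begin{proof}[Proof of Corollary~\ref{FiniteGroups}]
Both statements hold in every compact Lie group, the second by the theorem of Boothby and Wang~\cite{BW}. Apply them to the maximal compact subgroups.
\end{proof}

\section{Mod $p$ cohomology of symplectomorphism groups}

In this section $M$ is rational, cohomology has coefficients in $\F_p$, and $V$ is an elementary abelian $p$-group. We prove Theorem~\ref{Quillen} by showing that the cohomological counterpart of $\Psi_V$ also satisfies Lemma~\ref{Removal}.

\subsection{Lannes' functor}

For an unstable algebra $R$ over the Steenrod algebra, let $\Phi(R)$ be the profinite set of unstable algebra maps $R\to H^*BV$. For a $D$-space $X$ we abbreviate $\Phi(H^*X_D)$ to $\Phi(X)$. We write $C(\Phi)$ for the ring of continuous functions $\Phi\to\F_p$. We use the following properties of Lannes' functor $T_V$, see~\cite{La,HLS1,HLS2}.
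\begin{itemize}
\item[(L1)] $T_V$ is exact on unstable modules and commutes with tensor products and suspension. For an unstable algebra $R$, the degree zero part of $T_VR$ is $C(\Phi(R))$.
\item[(L2)] Let $W$ be a compact manifold, or a pair of such, with an action of a compact Lie group $K$. Then $T_VH_K^*(W)=\prod_hH^*_{Z(h)}(W^h)$, where $h$ runs over $\Rep(V,K)$ and $Z(h)$ is the centralizer of its image. In particular, $\Phi(H_K^*W)$ is the set of conjugacy classes of pairs consisting of $h\colon V\to K$ and a component of $W^h$.
\item[(L3)] A map of unstable algebras that induces a bijection on $\Phi$ for every $V$ is an $F$-isomorphism.
\end{itemize}

Let $\xi$ be an oriented vector bundle of rank $m$ over a space $B$, and let $\Th(\xi)=H^*(\xi,\xi\setminus0)$. By (L2), each $f\in\Phi(H^*B)$ determines a representation $V\to\SO(m)$. Let $d_\xi(f)$ be the dimension of its fixed subspace. The module $\Th(\xi)$ is obtained from $H^*_{\SO(m)}(D^m,S^{m-1})$ by extension of scalars. So (L1) and (L2) show that, over the open and closed set where $d_\xi=d$, the module $T_V\Th(\xi)$ is free over $T_VH^*B$ on one generator of degree $d$.

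If $\xi$ is stably complex, then $m$ is even and so is $d_\xi$. For odd $p$, this is because nontrivial irreducible real representations of $V$ have dimension two. For $p=2$, the odd Stiefel--Whitney classes vanish, which forces each nontrivial character to occur with even multiplicity.

\begin{lemma}\label{RemovalPhi}
Let $Z$ be a stratum in $X$, and let $U=X\setminus Z$. Then
\[\Phi(X)=\Phi(U)\sqcup\Phi(Z)_0,\]
where $\Phi(Z)_0$ is the set on which $n=d_\nu-d_\tau$ vanishes.
\end{lemma}

\begin{proof}
The map $s$ gives a section over $Z_D$ of the $N$-bundle over $X_D$. Extend it to a neighbourhood $W$ of $Z_D$. This also extends $\tau$, and a neighbourhood of the extended section is identified with the total space of $\tau$. Excision and the Thom isomorphisms for $\tau$ and $\nu$ give
\[H^*(X_D,U_D)\otimes_{H^*W}\Th(\tau)\cong H^*(\tau,\tau\setminus Z_D)\cong\Th(\nu)\]
as unstable $H^*W$-modules. (For the second isomorphism one can use the deformation to the normal bundle, so no invariant tubular neighbourhood is needed.)

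Put $I=T_VH^*(X_D,U_D)$. By the discussion above, $I$ is isomorphic as a $C(\Phi(X))$-module to $T_VH^*Z_D$ with degrees raised by the locally constant even function $n$. As $I$ vanishes in negative degrees, $n\geq0$. Hence $I^0\cong C(\Phi(Z)_0)$, and $I^1$ is supported on the image of $\Phi(Z)_0$ in $\Phi(X)$.

Applying $T_V$ to the cohomology sequence of the pair gives an exact sequence of $C(\Phi(X))$-modules
\[0\to I^0\to C(\Phi(X))\to C(\Phi(U))\to I^1.\]
Take stalks at $f\in\Phi(X)$. If $f$ has no preimage in $\Phi(U)$, the stalk of $I^0$ is $\F_p$, so $f$ has exactly one preimage in $\Phi(Z)_0$. Otherwise the stalk of $I^0$ is zero, so $f$ has no preimage in $\Phi(Z)_0$. The stalk of $I^1$ is then zero as well, and $f$ has exactly one preimage in $\Phi(U)$.
\end{proof}

\subsection{Proof of Theorem~\ref{Quillen}}

A $V$-pair in $X$ defines a map $BV\to X_D$, so there is a natural map
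\[\kappa\colon\Psi_V(X)\to\Phi(X).\]
Call $X$ \emph{good} if $\kappa$ is bijective. On a stratum, $\kappa$ takes $n_V$ to $n$. Lemmas~\ref{Removal} and~\ref{RemovalPhi} therefore show that $U$ is good if $X$ is, and that $X$ is good if $U$ and $Z$ are. We prove by induction on $b_2$ that both $\A_a$ and $\A_a\times M$ are good, where $a=[\om]$.

Let $b_2=2$, and let $W$ be a point or $M$. By Lemma~\ref{RationalBase}, the set of conjugacy classes of pairs consisting of $h\colon V\to K_k$ and a component of $W^h$ maps onto $\Psi_V(Z_k\times W)$. By~\eqref{Hirzebruch} and (L2), its map to $\Phi(Z_k\times W)$ is bijective. So each $Z_k\times W$ is good, and hence $\A_a\times W$ is good.

Let $b_2\geq3$. By induction $Y'$ is good, so $Y$ is good by Lemma~\ref{Blowup}. Since $\A_a\subset Y$, Proposition~\ref{Chain} shows that $\A_a$ is good.

We turn to $\A_a\times M$. By Lemma~\ref{Blowup}, the $M$-bundle over $(\A_a)_D$ is the blow-up of an $M'$-bundle along a section. Because of the section, and because the monodromy is trivial, the classes in $H^2(M')$ extend over the total space. The class $E$ extends as the class of the fibrewise exceptional divisor. Since $H^2(M)$ generates $H^*(M)$, the Leray--Hirsch theorem applies. For $f=\kappa(\rho,J)$ it gives
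\[H^*BV\otimes_{H^*(\A_a)_D}H^*(\A_a\times M)_D=H_V^*(M).\]
By (L2), the fibre of $\Phi(\A_a\times M)\to\Phi(\A_a)$ over $f$ is thus $\pi_0(M^\rho)$. The set $\pi_0(M^\rho)$ also maps onto the fibre of $\Psi_V(\A_a\times M)\to\Psi_V(\A_a)$ over $(\rho,J)$, compatibly with $\kappa$. So $\kappa$ is bijective on fibres, and $\A_a\times M$ is good.

This completes the induction. Statement (1) follows from~\eqref{BG} and Lemma~\ref{Moser}.

By Theorem~\ref{Finiteness}, the limit $R$ in statement (2) is a finite limit. Since $T_V$ is exact,
\[C(\Phi(R))=\varprojlim C(\Hom(V,E))=C(\Rep(V,G)).\]
So (1) says that $q$ induces a bijection on $\Phi$ for every $V$, and (2) follows from (L3). \qed

\begin{proof}[Proof of Corollary~\ref{Tori}]
For the Borel construction of an effective Hamiltonian action, localization gives $\pi_!(e\,p_1)=\sum\chi(S)(w_1^2+w_2^2)$. Here $S$ runs over the fixed components, which are points and spheres, and $w_1,w_2$ are the weights along $S$. The weights at a fixed point span the dual of the Lie algebra, so this form is positive definite.

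Conversely, suppose a bundle is given. Its structure group reduces to $G$ because $BT^r$ is simply connected. In a compact Lie group, every elementary abelian $p$-subgroup lies in a torus once $p$ is large. By Theorem~\ref{Finiteness} the same holds in $G$. Choose such a $p$, odd and not dividing the discriminant of the form, and restrict the bundle to $BV$, where $V=(\Z/p)^r\subset T^r$. By Theorem~\ref{Quillen}, its characteristic classes are those of a homomorphism $\rho\colon V\to G$. The form is nondegenerate modulo $p$ and is pulled back from $V/\ker\rho$, so $\rho$ is injective. Hence $G$ contains a torus of dimension at least $r$. Its action is Hamiltonian because $M$ is simply connected.
\end{proof}

\begin{example}
Let $M$ be obtained from $\CP^2$, with lines of area $1$, by $k$ blow-ups of the same size $\delta$, where $(k-1)\delta\geq1$. By~\cite{Pi}, $M$ has no Hamiltonian circle action. Theorem~\ref{Finiteness} shows that $G$ has only finitely many conjugacy classes of finite subgroups. By Theorem~\ref{Quillen}, for all large $p$ every class of positive degree in $H^*(BG;\F_p)$ is nilpotent. By Corollary~\ref{Tori}, $\pi_!(e\,p_1)$ vanishes for every symplectic $(M,\om)$-bundle over $\CP^\infty$. This last fact is symplectic rather than smooth, since $M$ is diffeomorphic to a toric surface.
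\end{example}

\begin{thebibliography}{99}

\bibitem{AGK} M. Abreu, G. Granja, N. Kitchloo, \emph{Compatible complex structures on symplectic rational ruled surfaces}, Duke Math. J. 148 (2009).
\bibitem{AM} M. Abreu, D. McDuff, \emph{Topology of symplectomorphism groups of rational ruled surfaces}, J. Amer. Math. Soc. 13 (2000).
\bibitem{ALLP} S. Anjos, J. Li, T.-J. Li, M. Pinsonnault, \emph{Stability of the symplectomorphism groups of rational surfaces}, Math. Ann. 389 (2024).
\bibitem{AS} M. Atallah, E. Shelukhin, \emph{Hamiltonian no-torsion}, arXiv:2008.11758.
\bibitem{BW} W. Boothby, H.-C. Wang, \emph{On the finite subgroups of connected Lie groups}, Comment. Math. Helv. 39 (1965).
\bibitem{Ca} S. Cattalani, \emph{Positivity of intersections and tameness of almost complex 4-manifolds}, arXiv:2401.17381.
\bibitem{Ch} W. Chen, \emph{Group actions on 4-manifolds: some recent results and open questions}, arXiv:0912.2662.
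\bibitem{CLW} W. Chen, T.-J. Li, W. Wu, \emph{Symplectic rational $G$-surfaces and equivariant symplectic cones}, arXiv:1708.07500.
\bibitem{CK1} R. Chiang, L. Kessler, \emph{Cyclic actions on rational ruled symplectic four-manifolds}, arXiv:1903.11475.
\bibitem{CK2} R. Chiang, L. Kessler, \emph{Homologically trivial symplectic cyclic actions need not extend to Hamiltonian circle actions}, J. Topol. Anal. 12 (2020).
\bibitem{El} F. Elkhadhra, \emph{$J$-pluripolar subsets and currents on almost complex manifolds}, Math. Z. 264 (2010).
\bibitem{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).
\bibitem{HLS1} H.-W. Henn, J. Lannes, L. Schwartz, \emph{The categories of unstable modules and unstable algebras over the Steenrod algebra modulo nilpotent objects}, Amer. J. Math. 115 (1993).
\bibitem{HLS2} H.-W. Henn, J. Lannes, L. Schwartz, \emph{Localizations of unstable $A$-modules and equivariant mod $p$ cohomology}, Math. Ann. 301 (1995).
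\bibitem{HS} H. Hofer, D. Salamon, \emph{Floer homology and Novikov rings}, in The Floer memorial volume, Birkh\"auser, 1995.
\bibitem{IS} S. Ivashkovich, V. Shevchishin, \emph{Structure of the moduli space in a neighborhood of a cusp-curve and meromorphic hulls}, Invent. Math. 136 (1999).
\bibitem{LM} F. Lalonde, D. McDuff, \emph{The classification of ruled symplectic 4-manifolds}, Math. Res. Lett. 3 (1996).
\bibitem{LP} F. Lalonde, M. Pinsonnault, \emph{The topology of the space of symplectic balls in rational 4-manifolds}, Duke Math. J. 122 (2004).
\bibitem{La} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien \'el\'ementaire}, Publ. Math. IH\'ES 75 (1992).
\bibitem{LL1} T.-J. Li, A.-K. Liu, \emph{General wall crossing formula}, Math. Res. Lett. 2 (1995).
\bibitem{LL2} T.-J. Li, A.-K. Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001).
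\bibitem{LZ} T.-J. Li, W. Zhang, \emph{Almost K\"ahler forms on rational 4-manifolds}, Amer. J. Math. 137 (2015).
\bibitem{LiZ} N. Lindsay, W. Zhang, \emph{Periodic symplectic and Hamiltonian diffeomorphisms on irrational ruled surfaces}, arXiv:2411.18580.
\bibitem{M1} D. McDuff, \emph{The moment map for circle actions on symplectic manifolds}, J. Geom. Phys. 5 (1988).
\bibitem{M2} D. McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. 3 (1990).
\bibitem{M3} D. McDuff, \emph{From symplectic deformation to isotopy}, in Topics in symplectic 4-manifolds, International Press, 1998.
\bibitem{M4} D. McDuff, \emph{Almost complex structures on $S^2\times S^2$}, Duke Math. J. 101 (2000).
\bibitem{Mu} I. Mundet i Riera, \emph{Finite subgroups of Ham and Symp}, arXiv:1605.05494.
\bibitem{Oh} Y.-G. Oh, \emph{Higher jet evaluation transversality of $J$-holomorphic curves}, arXiv:0904.3573.
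\bibitem{OA} OpenAI, \emph{Taming implies compatibility on four-manifolds}, preprint, 2026.
\bibitem{Pi} M. Pinsonnault, \emph{Maximal compact tori in the Hamiltonian groups of 4-dimensional symplectic manifolds}, arXiv:math/0612565.
\bibitem{Qu} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I, II}, Ann. of Math. 94 (1971).
\bibitem{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).
\bibitem{Ta} C. H. Taubes, \emph{Seiberg Witten and Gromov invariants for symplectic 4-manifolds}, International Press, 2000.
\bibitem{Ze} K. Zehmisch, \emph{Holomorphic jets in symplectic manifolds}, arXiv:1303.0486.

\end{thebibliography}

\end{document}
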